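\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\half}{\frac12}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Alt}{Alt}
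\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Repeated $(\chi,2)$-factors and orders of vanishing]
{On Repeated $(\chi,2)$-factors and the Order of Vanishing of $L$-functions of Unitary Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the order of vanishing of an $L$-function is measured by an automorphic multiplicity. Let $\sigma$ be a cuspidal representation of a quasi-split unitary group with cuspidal base change, and let $r$ be the order at $s=\half$ of the conjugate symplectic $L$-function $L(s,\sigma\times\chi)$. For $k\ge r-1$, the representation induced from $\sigma$ and $k$ copies of $\chi|\cdot|^{1/2}$ has exactly $2^{\fl{r/2}}$ linearly independent maps to the space of automorphic forms. For odd $k$, it embeds in that space if and only if $r\ge k$. We determine the multiplicity for every $k$ and every generic parameter, allow tempered cuspidal representations of $\GL_d$ in place of $\chi$, and prove an analogue for non-central zeros on general linear groups.
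\end{abstract}
\maketitle

\section{Introduction}

Fix a quadratic extension $E/F$ of number fields and a skew-Hermitian space $X$ over $E$ of dimension $m$, with unitary group $G$. Let $\sigma$ be a cuspidal automorphic representation of $G$ and $\chi$ a conjugate self-dual Hecke character of $E$. The programme of Rallis, and the $(\chi,b)$-theory of Jiang which refines it, ask for the meaning of the poles and zeros of $L(s,\sigma\times\chi)$ in terms of automorphic representations. Jiang and Wu \cite{JW} relate a pole at $s=\frac{b+1}{2}$ to a factor $(\chi,b)$ of the Arthur parameter of $\sigma$, to a pole of an Eisenstein series, to the occurrence of $\sigma$ in a theta correspondence, and to a period. Their boundary case $b=0$ is the condition $L(\half,\sigma\times\chi)\ne0$, for $\chi$ of the parity that makes the $L$-function conjugate symplectic.

At the centre, the invariant of arithmetic interest is the analytic rank
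\[
r=\ord_{s=1/2}L(s,\sigma\times\chi).
\]
Two pieces of information about $r$ are known to be visible in the discrete spectrum. Whether $r=0$ governs the non-vanishing of theta lifts (\cite{Wa}, \cite{GQT}, \cite{Ya}) and the distinction between residual and cuspidal representations (\cite{PS}, \cite{Moe}). The parity of $r$ enters Arthur's multiplicity formula (\cite{Ar}, \cite{Mok}). Neither distinguishes $r=1$ from $r=3$, or $r=2$ from $r=4$. First derivatives are reached by heights of cycles (\cite{GZ}, \cite{LL}), and higher derivatives have a comparable theory over function fields \cite{YZ}.

We show that, over any number field, $r$ itself is determined by its parity and a multiplicity in the ordinary space of automorphic forms. Let $G_k$ be the unitary group of the sum of $X$ and $k$ hyperbolic planes, let $\cA(G_k)$ be its space of automorphic forms, and put
\[
I_k=\Ind^{G_k(\A)}\bigl(\underbrace{\chi|\cdot|^{1/2}\otimes\cdots\otimes\chi|\cdot|^{1/2}}_{k}\otimes\,\sigma\bigr).
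\]
This corresponds to adding the factor $(\chi,2)$ to the parameter of $\sigma$ not once, as the discrete spectrum allows, but $k$ times. Suppose that $G$ is quasi-split and that the base change of $\sigma$ is cuspidal. Our main result (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}) gives
\begin{equation}\label{eq:intro}
\dim\Hom_{G_k(\A)}\bigl(I_k,\cA(G_k)\bigr)=2^{\fl{r/2}}\qquad\text{for all }k\ge\max(1,r-1).
\end{equation}
It also gives an occurrence criterion in the Witt tower of $X$: for odd $k$,
\[
I_k\text{ is isomorphic to a space of automorphic forms}\iff r\ge k.
\]
No condition is placed on the ramification or the archimedean components of $\sigma$, and the Ramanujan conjecture is not assumed. The character $\chi$ may be replaced by a tempered cuspidal representation $\tau$ of $\GL_d$, and we work in that generality. On general linear groups, a zero of order $r$ anywhere on the critical line gives the multiplicity $2^{\min(k,r)}$ (Theorem~\ref{thm:GL}).

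The reason for \eqref{eq:intro} is that the Eisenstein series in $k$ variables has a point of indeterminacy at $(\half,\dots,\half)$, where polar hyperplanes meet the zeros of the $L$-function. It has several leading terms there. They correspond to the generators of a fractional ideal in the ring of symmetric functions, which we identify with a Fitting ideal attached to the plane curve singularity $y^2=x^{2g+1}$, where $g=\fl{(r-1)/2}$.

The case $k=1$ is the familiar alternative between residual and cuspidal representations of Saito--Kurokawa type \cite{PS}. The closest other work known to us is that of Kapranov, Schiffmann and Vasserot \cite{KSV}. They found that zeros of the Riemann zeta function give cubic relations in the spherical Hall algebra of $\operatorname{Spec}\Z$, at the spectral points that occur in Theorem~\ref{thm:GL} for $\GL_3$. We borrow from them, and from Kazhdan and Okounkov \cite{KO}, the idea of treating constant terms as symmetrised rational functions. Multiplicities of zeros also appear in Zagier's toroidal forms \cite{Za} and in the spectral realisations of Connes \cite{Co} and Meyer \cite{Me}. There they are dimensions of generalised eigenspaces, in spaces cut out by the integral that represents the $L$-function. In \eqref{eq:intro} we count true eigenforms and impose no such condition.

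The sections are arranged as follows. Section~\ref{sec:eis} expresses multiplicities through a fractional ideal, which we call the content of the Eisenstein series. Section~\ref{sec:fitt} counts its generators; this gives the contribution of the cuspidal support of $I_k$ for every unitary group (Theorem~\ref{thm:block}). In Section~\ref{sec:support} we use the endoscopic classification to find the other cuspidal supports that contribute. There is at most one, and it comes from a cusp form with a $(\tau,2)$-factor. The main results are deduced in Section~\ref{sec:main}.

\section{Leading Terms of Certain Eisenstein Series}\label{sec:eis}

\subsection{Notation and preliminaries}\label{sec:notation}

Write $\A$ and $\A_E$ for the adeles of $F$ and $E$. A unitary cuspidal representation of $\GL_n(\A_E)$ is \emph{conjugate self-dual of sign $\pm$} if its Asai $L$-function $L(s,\cdot,\As^{\pm})$ has a pole at $s=1$. A \emph{generic parameter} for $G$ is a sum $\phi=\Pi_1\boxplus\cdots\boxplus\Pi_l$ of distinct such representations, of sign $(-1)^{m-1}$ and total degree $m\ge1$. We say that an irreducible space $\sigma$ of cusp forms on $G(\A)$ \emph{has parameter $\phi$} if every $\sigma_v$ lies in the $L$-packet of $\phi_v$ (\cite{Mok}, \cite{KMSW}). The Langlands exponents of $\sigma_v$ then have absolute value less than $\half$, by \cite{JS}.

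Fix such a $\sigma$. Fix also a cuspidal representation $\tau$ of $\GL_d(\A_E)$ which is tempered at every place and conjugate self-dual of sign $(-1)^m$. For $d=1$ this is a character $\chi$ with $\chi|_{\A^\times}=\varepsilon_{E/F}^m$. Put
\[
L(s,\sigma\times\tau)=\prod_iL(s,\Pi_i^\vee\times\tau),\qquad r=\ord_{s=1/2}L(s,\sigma\times\tau).
\]
The local factors are finite and non-zero at $\half$, so every partial $L$-function has the same order $r$.

Let $G_k$ be the unitary group of the sum of $X$ and $kd$ hyperbolic planes. It has a standard parabolic subgroup with Levi factor $(R_{E/F}\GL_d)^k\times G$. With $|\cdot|=|\det|_{\A_E}$ and normalised induction, put
\[
\pi_k=(\tau|\cdot|^{1/2})^{\otimes k}\otimes\sigma,\qquad I_k=\Ind^{G_k(\A)}\pi_k .
\]
All representations are modules over the global Hecke algebra $\cH$, so at the archimedean places they are $(\mathfrak g,K)$-modules.

We use the following property of a standard module \cite[IV.4, XI.2]{BW}.

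\smallskip
\noindent\textbf{(L)} \emph{The Langlands quotient is its only irreducible quotient and occurs in it once. The Langlands exponent of any other constituent has strictly smaller Euclidean norm.}
\smallskip

The representation $\tau_v\times\cdots\times\tau_v$ is irreducible and tempered, and the exponents of $\sigma_v$ are less than $\half$. Hence $I_{k,v}$ is a non-zero quotient of a standard module. We call its Langlands quotient $J_{k,v}$ and put $J_k=\otimes_vJ_{k,v}$. By the Gindikin--Karpelevich formula, $J_{k,v}$ is unramified for almost all $v$.

Now let $\bG$ be any connected reductive group over $F$, let $P=MN$ be a standard parabolic subgroup, and let $\pi$ be an irreducible space of cusp forms on $M(\A)$, not necessarily unitary. For $s\in\mathfrak a^*_{M,\C}$ we realise the representations $I(s)=\Ind\pi_s$ on one space $\mathcal V$ of $K$-finite vectors, and put $I=I(0)$. We have Eisenstein series $E(f,s)$ and intertwining operators $M(w,s)$, where $w$ runs over the Weyl elements of minimal length that take $M$ to a standard Levi subgroup \cite{MW}. Let $\cA(\pi)$ be the span of the Taylor coefficients at $s=0$ of the functions $Q(s)E(f,s)$, for $f\in\mathcal V$. Here $Q$ is a non-zero polynomial that makes them holomorphic; the span does not depend on $Q$.

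\begin{thm}[{Franke \cite{Fr}; see also \cite[\S1]{FS}, \cite[III.2, App.~II]{MW}}]\label{thm:franke}
The space $\cA(\bG)$ is the sum of the spaces $\cA(\pi)$. One has $\cA(w\pi)=\cA(\pi)$, and the sum is direct once the pairs $(M,\pi)$ are grouped according to their class up to isomorphism and conjugation.
\end{thm}

\subsection{The content of an Eisenstein series}\label{sec:content}

Let $W_0$ be the group of those $w$ with $wM=M$ and $w\pi\cong\pi$. Let $\cO$ be the ring of germs of holomorphic functions at $s=0$, let $\Lambda=\cO^{W_0}$, and let $\fm$ be the maximal ideal of $\Lambda$. If $S$ is a finite set of places outside which all data are unramified, an element $T$ of the spherical Hecke algebra $\cH^S$ acts on the $K^S$-fixed vectors of $I(s)$ by a germ $\hat T\in\Lambda$. Consider the following conditions.

\begin{enumerate}
\item[(E1)] $W_0$ is a product of symmetric groups, permuting coordinates on $\mathfrak a^*_{M,\C}$. For $u\in W_0$, the operator $M(u,s)$ preserves $\mathcal V$, is holomorphic at $0$, and satisfies $M(u,0)=\sgn(u)$.
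\item[(E2)] For each $w$ there is a product $c_w$ of integral powers of linear forms such that $N(w,s)=c_w(s)^{-1}M(w,s)$ is holomorphic and non-zero at $0$.
\item[(E3)] Each $I_v$ has a unique irreducible quotient. It occurs once in $I_v$, and it is unramified for almost all $v$.
\item[(E4)] For every $S$, the germs $\hat T$ with $T\in\cH^S$ are $\fm$-adically dense in $\Lambda$.
\end{enumerate}

Assume them. Put $\Alt=\sum_{u\in W_0}\sgn(u)u$, and let $\Delta$ be the product of the Vandermonde determinants of the factors of $W_0$. Thus $\Alt(\cO)=\Delta\Lambda$. The \emph{content} is the fractional ideal
\begin{equation}\label{eq:content}
\fC=\Delta^{-1}\Alt\Bigl(\sum_wc_w\cO\Bigr)
\end{equation}
of $\Lambda$. It contains $\Lambda$.

For $S$ large there is an element $h=h_S\otimes1_{K^S}$ of $\cH$ which acts on $I$ as an idempotent of rank one whose image generates $I$. To see this, choose for $v\in S$ the idempotent $e_v$ of a $K_v$-type of the irreducible quotient $J_v$ of $I_v$. The image of $e_v\cH_ve_v$ in the endomorphisms of $e_vI_v$ is a finite-dimensional algebra. By (E3), its simple module $e_vJ_v$ occurs once in $e_vI_v$. A primitive idempotent belonging to this simple module therefore has rank one. Its image is non-zero in $J_v$, so it generates $I_v$.

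Fix such an $h$. Let $\cA(\pi)^h$ be the space of $\varphi\in\cA(\pi)$ such that $h\varphi=\varphi$ and $T\varphi=\hat T(0)\varphi$ for all $T\in\cH^S$.

\begin{prop}\label{prop:content}
Assume \textup{(E1)--(E4)}. There are isomorphisms
\[
(\fC/\fm\fC)^*\xrightarrow{\ \ell\mapsto\Phi_\ell\ }\Hom_{\cH}(I,\cA(\pi))\longrightarrow\cA(\pi)^h,
\]
the second being evaluation at a non-zero vector of $hI$. If $\ell(1)\neq0$, then $\Phi_\ell$ is injective.
\end{prop}

\begin{proof}
\emph{Step 1: symmetric sections.} Let $W_0$ act on $\mathcal V\otimes\cO$ by
\[
(uf)(us)=\sgn(u)M(u,s)f(s).
\]
This action is semilinear and commutes with $\cH$. By (E1) it is trivial on the fibre at $0$. Let $\bI$ be the module of invariants. Averaging the constant sections gives a map $\mathcal V\to\bI$. By Nakayama's lemma, applied to each $K$-isotypic part, it takes a basis of $\mathcal V$ adapted to these parts to an $\cO$-basis of $\mathcal V\otimes\cO$. Hence $\bI\cong\mathcal V\otimes\Lambda$, the module $\bI$ spans $\mathcal V\otimes\cO$ over $\cO$, and $\bI/\fm\bI=I$ as $\cH$-modules.

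Choose a $W_0$-invariant product of linear forms $Q$ such that all $Qc_w$ are polynomials. The singularities of a cuspidal Eisenstein series are those of its constant terms \cite[IV.1.9]{MW}, so $QE$ is holomorphic at $0$. For $f\in\bI$, the functional equation shows that $E(f(s),s)$ is alternating in $s$. Thus
\[
\cE(f)=\Delta^{-1}E(f(s),s)
\]
is a function on $\bG(\A)$ with values in $Q^{-1}\Lambda$. The map $\cE$ is $\Lambda$-linear and $\cH$-equivariant.

Call a linear form $\ell$ on $Q^{-1}\Lambda$ \emph{continuous} if it vanishes on $\fm^nQ^{-1}\Lambda$ for some $n$. Multiplication by $\Delta$, from $\Lambda$ to $\cO$, has the $\Lambda$-linear left inverse $|W_0|^{-1}\Delta^{-1}\Alt$. So the continuous forms are exactly the maps $a\mapsto\partial(Q\Delta a)(0)$, with $\partial$ a differential operator with constant coefficients. Since $\bI$ spans $\mathcal V\otimes\cO$, it follows that $\cA(\pi)$ is the span of the functions $\ell(\cE(f))$, with $f\in\bI$ and $\ell$ continuous.

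\emph{Step 2: the values of $\cE$ generate $\fC$.} A form in $\cA(\pi)$ vanishes if and only if its constant terms along the parabolic subgroups associate to $P$ vanish \cite[I.3.4, II.1.7]{MW}. For $f\in\bI$, the part of the constant term of $\cE(f)$ that belongs to a coset $wW_0$ is
\[
\Delta^{-1}\sum_{u\in W_0}M(wu,s)f(s)=\Delta^{-1}\Alt\bigl(M(w,s)f(s)\bigr).
\]
Different cosets give different cuspidal representations $w\pi$, so their parts remain independent after $\ell$ is applied. Translate the argument on the left by $\exp H$, with $H\in\mathfrak a_{wM}$. We find that $\ell\circ\cE=0$ if and only if
\begin{equation}\label{eq:coset}
\ell\Bigl(\Delta^{-1}\Alt\bigl(e^{\langle ws,H\rangle}\,(M(w,s)f(s))(x)\bigr)\Bigr)
\end{equation}
vanishes for all $w$, $H$, $f$ and $x\in\bG(\A)$. Differentiating in $H$, we may replace the exponential by an arbitrary polynomial in $s$, and by continuity by an arbitrary element of $\cO$. By (E2), the germs $(M(w,s)f(s))(x)$ generate the $\cO$-module $c_w\cO$. So $\ell\circ\cE=0$ if and only if $\ell(\fC)=0$.

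By Krull's intersection theorem, a submodule of $Q^{-1}\Lambda$ is determined by the continuous forms that kill it. Hence the values of the functions $\cE(f)$ generate $\fC$.

\emph{Step 3: the maps $\Phi_\ell$.} By the Artin--Rees lemma, a linear form $\ell$ on $\fC/\fm\fC$ extends to a continuous form on $Q^{-1}\Lambda$. The map $f\mapsto\ell(\cE(f))$ does not depend on the extension, and it kills $\fm\bI$. It therefore defines $\Phi_\ell:I\to\cA(\pi)$. By Step 2, $\ell\mapsto\Phi_\ell$ is injective. The second map of the proposition is injective because $hI$ generates $I$.

\emph{Step 4: the composite is surjective.} The operator $h$ acts on $\bI$ through a free summand of finite rank, and modulo $\fm$ it is an idempotent of rank one. Since $\Lambda$ is Henselian,
\[
\bI=\Lambda f_0\oplus\bI',\qquad hf_0\in(1+\fm)f_0,\qquad h\bI'\subset\fm\bI'.
\]
Let $\varphi\in\cA(\pi)^h$. By Step 1 we can write
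\[
\varphi=\ell_0(\cE(f_0))+\sum_i\ell_i(\cE(f_i))
\]
with $f_i\in\bI'$. Applying a high power of $h$, we get $\varphi=\ell(\cE(f_0))$ for some continuous $\ell$.

By Nakayama's lemma, $f_0$ generates $\bI$ under $\Lambda\otimes\cH$. A continuous form that kills the $\Lambda$-module generated by the values of $\cE(f_0)$ therefore kills $\fC$. So these values generate $\fC$. The vector $f_0$ is fixed by $K^S$, and the equations $T\varphi=\hat T(0)\varphi$ say that $\ell$ kills $(\hat T-\hat T(0))\cE(f_0)(x)$ for all $T$ and $x$. By (E4) and continuity, $\ell(\fm\fC)=0$. Thus $\varphi=\Phi_\ell(f_0(0))$, and $f_0(0)$ spans $hI$.

\emph{Step 5: injectivity.} Let $\ell\in(\fC/\fm\fC)^*$ and take $w=1$ in \eqref{eq:coset}. The argument of $\ell$ lies in $\Lambda$, and $\ell(a)=\ell(1)a(0)$ for $a\in\Lambda$. So \eqref{eq:coset} is a polynomial in $H$ whose part of degree $\deg\Delta$ is a fixed non-zero multiple of $\ell(1)\Delta(H)f(0)(x)$. If $\ell(1)\ne0$, this shows that $\Phi_\ell$ is injective.
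\end{proof}

\subsection{The case of unitary groups}

For $\pi=\pi_k$ we use the coordinates $s=(s_1,\dots,s_k)$ in which the $a$-th factor of $\pi_s$ is $\tau|\cdot|^{1/2+s_a}$. The elements $w$ are the signed permutations of $k$ letters. Up to scaling, the positive roots are $e_a\pm e_b$ for $a<b$, and $e_a$. For an integer $\rho\ge-1$ put
\begin{equation}\label{eq:cw}
c_w^{(\rho)}(s)=\prod_{we_a<0}s_a^{\rho}\prod_{\substack{a<b\\ w(e_a+e_b)<0}}(s_a+s_b)^{-1}.
\end{equation}

\begin{lemma}\label{lem:sigma}
The datum $\pi_k$ satisfies \textup{(E1)--(E4)}, with $W_0=S_k$ and $c_w=c_w^{(r-1)}$.
\end{lemma}

\begin{proof}
A sign change alters the exponents of $\pi_k$, so $W_0=S_k$. The intertwining operator for $\tau|\cdot|^z\otimes\tau$ on $\GL_{2d}$ is holomorphic at $z=0$ and equals $-1$ there \cite[Prop.~6.3]{KS}. This gives (E1). Condition (E3) was checked in Subsection~\ref{sec:notation}.

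For (E2), a reduced decomposition of $w$ writes $M(w,s)$ as a product of rank one operators, one for each positive root made negative by $w$. The operator for $e_a-e_b$ is holomorphic at $0$. On vectors unramified outside $S$, the operators for $e_a+e_b$ and for $e_a$ are the products of the local operators at $S$ with, respectively,
\[
\frac{L^S(1+s_a+s_b,\tau\times\tau^\vee)}{L^S(2+s_a+s_b,\tau\times\tau^\vee)}
\]
and
\[
\frac{L^S(\half+s_a,\sigma\times\tau)\,L^S(1+2s_a,\tau,\As^{(-1)^m})}
{L^S(\frac32+s_a,\sigma\times\tau)\,L^S(2+2s_a,\tau,\As^{(-1)^m})}.
\]
Up to units of $\cO$, these are $(s_a+s_b)^{-1}$ and $s_a^{r-1}$. The local operators converge absolutely near $s=0$, because $\tau_v$ is tempered and the exponents of $\sigma_v$ are less than $\half$. So $N(w,s)$ is holomorphic at $0$.

Define $w_1$ by $w_1e_a=-e_{k+1-a}$. It makes negative exactly the roots $e_a+e_b$ and $e_a$, and its local operators at $0$ are convergent intertwining integrals, which are non-zero. Hence $N(w_1,0)\ne0$. The longest element $w_0$ lies in $w_1S_k$, so $N(w_0,0)\neq0$ by (E1). A reduced decomposition of any $w$ extends to one of $w_0$. Thus $N(w_0,s)$ is $N(w,s)$ followed by a holomorphic operator, and $N(w,0)\ne0$.

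For (E4), take $v\notin S$ split in $E$, with residue field of order $q$. For $n\geq1$, the trace of the $n$-th power of the Satake parameter of $I(s)_v$ is of the form $\hat T$. It equals
\[
\sum_\beta\beta^nq^{-n\lambda_\beta(s)},
\]
where $\beta$ runs over the eigenvalues at $s=0$, with multiplicity, and each $\lambda_\beta$ is $0$ or some $\pm s_a$. The eigenvalues with $\lambda_\beta=s_a$ have absolute value $q^{-1/2}$ and do not depend on $a$. Those with $\lambda_\beta=-s_a$ have absolute value $q^{1/2}$.

Modulo $\fm^N$, the sum is a finite combination of the linearly independent functions $n\mapsto n^j\beta^n$. Each coefficient therefore lies in the image of $\cH^S$ in $\Lambda/\fm^N$. For $j\ge1$, one of these coefficients is a non-zero multiple of $\sum_as_a^j$. The power sums generate $\Lambda/\fm^N$, which proves (E4).
\end{proof}

\begin{lemma}\label{lem:CAP}
Suppose that $\Sigma$ is a space of cusp forms on $G_1(\A)$ isomorphic to $J_1$. Then the cuspidal datum
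\[
\pi_k'=(\tau|\cdot|^{1/2})^{\otimes(k-1)}\otimes\Sigma
\]
for $G_k$ satisfies \textup{(E1)--(E4)} in $k-1$ variables, with $c_w=c_w^{(r-2)}$. Its induced representation $I_k'$ is a quotient of $I_k$, and every map $I_k\to\cA(\pi_k')$ factors through $I_k'$.
\end{lemma}

\begin{proof}
A surjection $I_1\to\Sigma$ induces a surjection $I_k\to I_k'$, which gives (E3). The proofs of (E1) and (E4) are unchanged. An element $h$ chosen for $I_k$ also serves for $I_k'$.

Let $w$ be a signed permutation of the first $k-1$ letters, and put $s'=(s_1,\dots,s_{k-1})$. The map $I_1\to\Sigma$ induces surjections $\pr$ on the sources and targets of the intertwining operators, and
\[
\pr\circ M(w,(s',0))=M'(w,s')\circ\pr ,
\]
where $M'$ is the operator for $\pi'_k$. Indeed, for $\Re s'$ far in the positive chamber both operators are convergent integrals over the same unipotent group. The root $e_a+e_k$ is made negative by $w$ exactly when $e_a$ is. Therefore
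\[
c_w^{(r-1)}(s',0)=c_w^{(r-2)}(s'),
\]
and the holomorphy in (E2) follows from Lemma~\ref{lem:sigma}.

Let $f$ span $hI_k$. As $f$ generates $I_k$, the vector $N(w,0)f$ is non-zero, and it is fixed by $h$. The character of an induced representation does not change when the inducing datum is conjugated by $w$. So every positive power of $h$ has trace $1$ on both $\Ind(w\pi_k)$ and $\Ind(w\pi_k')$, and $h$ is nilpotent on the kernel of $\pr$. Hence $\pr N(w,0)f\ne0$, which completes (E2).

Finally, we have injections
\[
\Hom(I_k',\cA(\pi_k'))\to\Hom(I_k,\cA(\pi_k'))\to\cA(\pi_k')^h .
\]
Their composite is bijective by Proposition~\ref{prop:content}, so the first is bijective.
\end{proof}

\section{Certain Fitting Ideals}\label{sec:fitt}

\subsection{The number of generators}

We write $\Fitt$ for the zeroth Fitting ideal of a module, which is generated by the maximal minors of any presentation. For a module $\mathfrak a$ over a local ring, $\mu(\mathfrak a)$ is the minimal number of generators.

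Let $\Lambda$ be the ring of convergent power series in $u_0,\dots,u_{n-1}$, in $v_0,\dots,v_{n-1}$, and possibly in further variables. For $g\ge0$ put
\[
U=x^n+\sum_{i<n}u_ix^i,\qquad V=\sum_{i<n}v_ix^i,\qquad
\fF_g=\Fitt_\Lambda\bigl(\Lambda[x]/(x^g,U,V)\bigr).
\]
The resultant $\Res(U,V)$ generates the Fitting ideal of $\Lambda[x]/(U,V)$, so it lies in $\fF_g$.

\begin{prop}\label{prop:fitt}
We have $\mu(\fF_g)=2^{\min(g,n)}$. Moreover, $\Res(U,V)\notin\fm\fF_g$ if and only if $g\ge n$.
\end{prop}

\begin{proof}
We first describe generators in a general situation. Let $B$ be a commutative $\C$-algebra, let $Z\in B[x]$ be monic of degree $p$, and let $Y_1,Y_2\in B[x]$. For $0\le j\le p$ put $C_j=\C[x_1,\dots,x_p]^{S_j\times S_{p-j}}$, and for $\xi\in C_j$ put
\[
\partial_j(\xi)=\sum_{u\in S_p/(S_j\times S_{p-j})}u\Bigl(\frac{\xi}{\prod_{a\le j<b}(x_a-x_b)}\Bigr).
\]
This is a symmetric polynomial. Extend $\partial_j$ linearly over $B$, and evaluate symmetric polynomials at the roots of $Z$, that is, express them through the coefficients of $Z$. We obtain elements
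\[
m_j(\xi)=\partial_j\Bigl(\xi\prod_{a\le j}Y_1(x_a)\prod_{b>j}Y_2(x_b)\Bigr)\in B .
\]

In the free module $B[x]/(Z)$, the determinant of $p$ elements $\xi_1,\dots,\xi_p$ is $\det(\xi_i(x_a))$ divided by the Vandermonde determinant. Take $j$ of these elements of the form $x^\alpha Y_1$ and the others of the form $x^\beta Y_2$. By Laplace expansion the determinant is zero or $\pm m_j(\xi)$, where $\xi$ is a Schur polynomial in $x_1,\dots,x_j$ times a Schur polynomial in the other variables. All such products occur, and they span $C_j$.

Over the symmetric polynomials, $C_j$ is free on the Schur polynomials $S_\nu(x_1,\dots,x_j)$ with $\nu$ in a $j\times(p-j)$ box. Therefore
\begin{equation}\label{eq:gens}
\Fitt\bigl(B[x]/(Z,Y_1,Y_2)\bigr)\ \text{ is generated by the $2^p$ elements }m_j(S_\nu).
\end{equation}

Suppose that $Z=x^p$ and that $Y_1,Y_2$ have degree less than $p$, with independent indeterminates as coefficients. We claim that the elements in \eqref{eq:gens} are linearly independent over $\C$. The form $m_j(S_\nu)$ has bidegree $(j,p-j)$, so we may fix $j$. The quotient of $C_j$ by the symmetric polynomials without constant term is the cohomology ring of the Grassmannian of $j$-planes in $\C^p$. On it, $(\xi,\xi')\mapsto\partial_j(\xi\xi')(0)$ is the Poincar\'e pairing, up to sign.

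Let $\xi$ be a linear combination of the $S_\nu$ with $m_j(\xi)=0$, and specialise $Y_2$ to $1$. As $Y_1$ varies, the products $\prod_{a\le j}Y_1(x_a)$ span the symmetric polynomials in $x_1,\dots,x_j$ of degree less than $p$ in each variable. These include all the $S_\nu$. Poincar\'e duality gives $\xi=0$, and the claim follows.

Now let $g\le n$. Take $Z=x^g$, and let $Y_1,Y_2$ be the truncations of $U,V$ modulo $x^g$. Then $\fF_g$ is generated by $2^g$ linearly independent forms of degree $g$. Hence $\mu(\fF_g)=2^g$ and $\fF_g\cap\fm^{g+1}=\fm\fF_g$. The resultant is homogeneous of degree $n$ in the $v_i$, so it lies in $\fm\fF_g$ when $g<n$.

Finally let $g\ge n$; we may assume that $n\geq1$. Taking $(Z,Y_1,Y_2)=(U,V,x^g)$ in \eqref{eq:gens} gives $2^n$ generators of $\fF_g$, and the one with $j=n$ is $\Res(U,V)$. It remains to show that $\mu(\fF_g)\ge2^n$.

Let $\theta$ be the local endomorphism of $\Lambda$ which sends the coefficients of $V$ to those of the remainder of $x^{g-n}V$ modulo $U$, and fixes the other variables. Fitting ideals commute with base change, and multiplication by $x$ on $\Lambda[x]/(U)$ has determinant $\pm u_0$. Hence
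\[
\theta(\fF_g)\Lambda=\Fitt\bigl(\Lambda[x]/(U,\,x^{g-n}V,\,x^{g-n}x^n)\bigr)=u_0^{g-n}\fF_n .
\]
It follows that $\mu(\fF_g)\ge\mu(\fF_n)=2^n$.
\end{proof}

\begin{rmk}
The count $2^p$ for $Z=x^p$ is familiar in other guises: as the dimension of a Weyl module for $\mathfrak{sl}_2[t]$ \cite{CP}, and as the number of differentially homogeneous polynomials of degree $p$ in two variables \cite{Re}.
\end{rmk}

\subsection{The content as a Fitting ideal}

Return to $W_0=S_k$ and $\Lambda=\cO^{S_k}$. Let $\fC_{k,\rho}$ be the fractional ideal \eqref{eq:content} formed with the functions \eqref{eq:cw}.

\begin{prop}\label{prop:count}
\begin{enumerate}
\item If $\rho\ge0$, then $\mu(\fC_{k,\rho})=2^{\min(\fl{\rho/2},\fl{k/2})}$, and $1\notin\fm\fC_{k,\rho}$ if and only if $\fl{\rho/2}\ge\fl{k/2}$.
\item If $\rho=-1$ and $k\ge1$, then $\mu(\fC_{k,\rho})=1$ and $1\in\fm\fC_{k,\rho}$.
\end{enumerate}
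\end{prop}

\begin{proof}
For $T\subset\{1,\dots,k\}$ let $T^c$ be its complement and $\Delta_T$ its Vandermonde determinant, and put
\[
s_T=\prod_{a\in T}s_a,\qquad D_T=\prod_{a<b\ \text{in}\ T}(s_a+s_b),\qquad D=D_{\{1,\dots,k\}}.
\]
Let $T$ be the set of $a$ with $we_a<0$. Then $w(e_a+e_b)$ can be negative only if $a$ or $b$ lies in $T$. All these roots become negative if $w$ sends the $e_a$ with $a\in T$ to $-e_1,\dots,-e_{|T|}$. Hence
\begin{equation}\label{eq:DC}
D\,\fC_{k,\rho}=\Delta^{-1}\sum_T\Alt\bigl(s_T^{\rho}D_{T^c}\,\cO\bigr).
\end{equation}
If $\rho=-1$, the term with $T^c$ empty contains all the others. So $\fC_{k,-1}=(Ds_1\cdots s_k)^{-1}\Lambda$, which proves (2).

Let $\rho\ge0$ and $g=\fl{\rho/2}$. Consider the ring
\[
R=\C[y^2]+y^\rho\C[y]=\C[y^2]\oplus y^{2g+1}\C[y^2].
\]
We claim that $D\fC_{k,\rho}$ is generated by the quotients
\begin{equation}\label{eq:alternants}
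\Delta^{-1}\det\bigl(\xi_i(s_a)\bigr),\qquad \xi_1,\dots,\xi_k\in R.
\end{equation}

To see that these lie in \eqref{eq:DC}, we may take $j$ of the $\xi_i$ in $y^\rho\C[y]$ and the others in $\C[y^2]$. Expand along the first group of rows. The minor in the variables of $T$ is divisible by $s_T^\rho$. The complementary minor is divisible by the Vandermonde determinant of the squares, which is $D_{T^c}\Delta_{T^c}$. So \eqref{eq:alternants} lies in \eqref{eq:DC}.

Conversely, in a term of \eqref{eq:DC} we may first antisymmetrise in $T$ and in $T^c$ separately. This gives
\[
\Alt\bigl(\xi\cdot s_T^\rho\Delta_T\cdot D_{T^c}\Delta_{T^c}\bigr),
\]
with $\xi$ symmetric in each of the two sets. Such a $\xi$ is a $\Lambda$-linear combination of Schur polynomials in the variables of $T$. When $\xi$ is a Schur polynomial, the expression is a constant multiple of $\det(\xi_i(s_a))$, where $|T|$ of the $\xi_i$ are powers of $y$ of degree at least $\rho$ and the others are $1,y^2,y^4,\dots$. This proves the claim.

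Put $x=y^2$ and write
\[
P(y)=\prod_a(y-s_a)=P_0(x)+yP_1(x).
\]
The elements \eqref{eq:alternants} are, up to sign, the determinants of $k$-tuples from $R$ in the free module $\Lambda[y]/(P)$. They therefore generate the Fitting ideal of
\[
\Lambda[y]\big/\bigl(P\Lambda[y]+\Lambda R\bigr)\cong\Lambda[x]/(x^g,P_0,P_1),
\]
where the isomorphism takes the odd part of a polynomial and divides it by $y$. In the same way, with $\C[y^2]$ in place of $R$, we see that $D$ generates the Fitting ideal of $\Lambda[x]/(P_0,P_1)$.

Let $n=\fl{k/2}$. If $k$ is even, put $(U,V)=(P_0,P_1)$. If $k$ is odd, put $(U,V)=(P_1,P_0-cP_1)$, where $c$ is the coefficient of $x^n$ in $P_0$. In both cases $U$ is monic of degree $n$ and $\deg V<n$. Their remaining coefficients, together with $c$ when $k$ is odd, are coordinates for $\Lambda$. So $D\fC_{k,\rho}=\fF_g$ and $D\Lambda=\Res(U,V)\Lambda$. Part (1) now follows from Proposition~\ref{prop:fitt}.
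\end{proof}

From now on we put
\[
g=\max\bigl(0,\fl{(r-1)/2}\bigr).
\]
Proposition~\ref{prop:content}, Lemma~\ref{lem:sigma} and Proposition~\ref{prop:count} give the following result, in which $G$ need not be quasi-split.

\begin{thm}\label{thm:block}
For every $k\ge1$,
\[
\dim\Hom\bigl(I_k,\cA(\pi_k)\bigr)=2^{\min(g,\fl{k/2})}.
\]
\end{thm}

\section{Cuspidal Supports and $(\tau,2)$-factors}\label{sec:support}

In this section $G$ is quasi-split. We use Mok's endoscopic classification \cite{Mok}, whose remaining inputs are supplied by \cite{AGIKMS} and \cite{HD}. We need two statements.

\smallskip
\noindent\textbf{(A)} \cite[Thm.~2.5.2]{Mok} \emph{The discrete spectrum of a quasi-split unitary group is a sum over global Arthur parameters $\psi$, each a sum of distinct simple parameters. The part belonging to $\psi$ is the sum of those members of the global packet, counted with their multiplicities in the local packets, whose character is Arthur's character $\epsilon_\psi$.}

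\smallskip
\noindent\textbf{(B)} \emph{Let $\phi_{\psi_v}$ be the Langlands parameter attached to $\psi_v$. Each member of its $L$-packet occurs exactly once in the packet of $\psi_v$, with the character pulled back from the component group of $\phi_{\psi_v}$. The exponent of any other member has smaller norm than that of $\phi_{\psi_v}$.}
\smallskip

Statement (B) is obtained in the proof of \cite[Prop.~8.4.1]{Mok}, which follows \cite[Prop.~7.4.1]{Ar}. One expands the endoscopic character identities for $\psi_v$ in standard characters. The terms of largest exponent are the identities for $\phi_{\psi_v}$, and Fourier inversion on the component group gives (B). If $\psi_v$ is unbounded, its packet is defined by induction from a bounded parameter, and induction preserves the shape of this expansion.

\begin{lemma}\label{lem:support}
Let $\pi$ be a cuspidal datum for $G_k$ with $\Hom(I_k,\cA(\pi))\ne0$. Then, up to conjugation, $\pi$ is isomorphic to
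\[
(\tau|\cdot|^{1/2})^{\otimes k}\otimes\sigma\qquad\text{or}\qquad(\tau|\cdot|^{1/2})^{\otimes(k-1)}\otimes J_1 .
\]
\end{lemma}

\begin{proof}
Write $\pi=\tau_1\otimes\cdots\otimes\tau_j\otimes\Sigma$, where $\Sigma$ is cuspidal on a quasi-split unitary group and has Arthur parameter $\psi$. Every irreducible subquotient of $\cA(\pi)$ under $G_k(F_v)$ is a constituent of $\Ind\pi_v$. So $J_{k,v}$ is a constituent of $\Ind\pi_v$ for every $v$.

Compare Satake parameters and apply the classification theorem of \cite{JS}. The $\tau_i$, their conjugate duals, and the cuspidal support of $\psi$ together make up the following multiset: each $\Pi_i$ once, and each of $\tau|\cdot|^{\pm1/2}$ exactly $k$ times. As the $\Pi_i$ are distinct and conjugate self-dual, none of them is among $\tau_1,\dots,\tau_j$. So we may assume that all $\tau_i$ equal $\tau|\cdot|^{1/2}$. The simple factors of $\psi$ are distinct, so either $j=k$ and $\psi=\phi$, or $j=k-1$ and $\psi=\phi\boxplus(\tau,2)$.

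Adjoin $j$ copies of $\tau_v|\cdot|^{1/2}$ to the Langlands data of $\Sigma_v$. The standard module with the resulting data contains every constituent of $\Ind\pi_v$, and in particular $J_{k,v}$. By (B), the norm of its exponent is at most that of $J_{k,v}$. By (L), $J_{k,v}$ must be its Langlands quotient. Comparing Langlands data, we get $\Sigma_v\cong\sigma_v$ if $j=k$, and $\Sigma_v\cong J_{1,v}$ if $j=k-1$.
\end{proof}

Define
\[
\delta=\begin{cases}1&\text{if $r>0$ and $\varepsilon(\half,\Pi_i^\vee\times\tau)=1$ for all $i$,}\\0&\text{otherwise.}\end{cases}
\]
The functional equation gives $\prod_i\varepsilon(\half,\Pi_i^\vee\times\tau)=(-1)^r$. So $r$ is even when $\delta=1$.

\begin{lemma}\label{lem:delta}
The cuspidal multiplicity of $\sigma$ is $1$, and that of $J_1$ is $\delta$.
\end{lemma}

\begin{proof}
The first assertion follows from (A) and (B). Let $\psi=\phi\boxplus(\tau,2)$. Its component group is generated by the elements that are $-1$ on a single $\Pi_i$, and on such an element $\epsilon_\psi$ takes the value $\varepsilon(\half,\Pi_i^\vee\times\tau)$.

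The representation $J_{1,v}$ belongs to the $L$-packet of $\phi_{\psi_v}$. Its Langlands data have the same tempered part on the unitary factor as those of $\sigma_v$, so it has the same character. As $\sigma$ is automorphic, the global character of $J_1$ is trivial. By (A) and (B), $J_1$ occurs in the discrete spectrum once if all the root numbers are $1$, and not at all otherwise.

If $r=0$, the Eisenstein series for $\pi_1$ has a pole at $s=0$. Its residues are square integrable, so they span a non-cuspidal copy of $J_1$. There is then no cuspidal copy.

If $r>0$, this Eisenstein series is holomorphic at $0$. By Theorem~\ref{thm:block}, its value spans $\Hom(I_1,\cA(\pi_1))$. No non-zero form in its image is square integrable, because the constant term contains the inducing section, whose exponent is $\half$. By Theorem~\ref{thm:franke} and Lemma~\ref{lem:support}, the non-cuspidal part of a discrete copy of $J_1$ lies in this image, so it is zero. Thus every discrete copy is cuspidal.
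\end{proof}

\section{Multiplicities and Orders of Vanishing}\label{sec:main}

\subsection{Central zeros}

We can now prove the main result. The notation is that of Subsection~\ref{sec:notation}.

\begin{thm}\label{thm:main}
Let $G$ be a quasi-split unitary group in $m$ variables, and let $\sigma$ be a cuspidal representation of $G$ with generic parameter. Let $\tau$ be an everywhere tempered cuspidal representation of $\GL_d(\A_E)$, conjugate self-dual of sign $(-1)^m$. Put $r=\ord_{s=1/2}L(s,\sigma\times\tau)$ and $g=\max(0,\fl{(r-1)/2})$, and let $\delta$ be as in Section~\ref{sec:support}. For every $k\ge1$ the following hold.
\begin{enumerate}
\item We have
\[
\dim\Hom_{G_k(\A)}\bigl(I_k,\cA(G_k)\bigr)=2^{\min(g,\fl{k/2})}+\delta\cdot2^{\min(g,\fl{(k-1)/2})}.
\]
\item The representation $I_k$ embeds in $\cA(G_k)$ if and only if $r\ge2\fl{k/2}+1$.
\end{enumerate}
\end{thm}

\begin{proof}
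By Theorem~\ref{thm:franke} and Lemmas~\ref{lem:support} and~\ref{lem:delta}, the space in (1) is $\Hom(I_k,\cA(\pi_k))$ if $\delta=0$. If $\delta=1$, it is
\[
\Hom(I_k,\cA(\pi_k))\oplus\Hom(I_k,\cA(\pi_k')).
\]
The first summand is given by Theorem~\ref{thm:block}. The second is given by Lemma~\ref{lem:CAP}, Proposition~\ref{prop:content} and Proposition~\ref{prop:count}, with $k-1$ variables and $\rho=r-2$. Here $r$ is even and positive, so $\fl{\rho/2}=g$. This proves (1).

Let $\fC=\fC_{k,r-1}$. By Proposition~\ref{prop:count}, the inequality in (2) is equivalent to $1\notin\fm\fC$. If it holds, some $\ell\in(\fC/\fm\fC)^*$ has $\ell(1)\ne0$, and then $\Phi_\ell$ is injective.

Suppose instead that $1\in\fm\fC$. Choose a place $v$ which splits in $E$ and at which all data are unramified, with residue field of order $q$. Then $I_k(s)_v$ is an unramified principal series of a general linear group. It contains exactly once the $K_v$-type inflated from the Steinberg representation over the residue field. An intertwining operator, normalised to fix the spherical vector, acts on this type by
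\[
\prod_\alpha\frac{\xi_\alpha-q^{-1}}{1-q^{-1}\xi_\alpha},
\]
where $\alpha$ runs over the absolute roots made negative and $\xi_\alpha$ is the corresponding ratio of Satake eigenvalues. This follows from the rank one formulas of \cite[\S3]{Ca}.

At $s=0$ we have $|\xi_\alpha|\le1$, so the denominators are units. If $w(e_a+e_b)<0$, one of the $\xi_\alpha$ is $q^{-1-s_a-s_b}$. If $we_a<0$, one of them is $q^{-1-2s_a}$. The product is therefore divisible by the denominator of $c_w$.

It follows that if $f\in\bI$ has Steinberg type at $v$, then all $M(w,s)f(s)$ are holomorphic at $0$. So $\cE(f)$ takes values in $\Lambda\subset\fm\fC$, and every $\Phi_\ell$ kills $f(0)$. For $k=1$, the same formula shows that the Steinberg type does not occur in $J_{1,v}$. Hence it does not occur in $I'_{k,v}$, and by Lemma~\ref{lem:CAP} every map $I_k\to\cA(\pi_k')$ kills $f(0)$ as well. So no map $I_k\to\cA(G_k)$ is injective.
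\end{proof}

\begin{cor}\label{cor:main}
Assume in addition that the parameter of $\sigma$ is a single cuspidal representation. Then
\[
\dim\Hom_{G_k(\A)}\bigl(I_k,\cA(G_k)\bigr)=2^{\fl{r/2}}\qquad\text{for all }k\ge\max(1,r-1).
\]
\end{cor}

\begin{proof}
Now $\delta=1$ exactly when $r$ is even and positive. In that case $g=\frac r2-1$, and both terms in Theorem~\ref{thm:main}(1) equal $2^g$. Otherwise $g=\fl{r/2}$, and the single term equals $2^g$.
\end{proof}

\begin{rmk}
Let $A$ be an elliptic curve over $\Q$ without complex multiplication, and let $E$ be imaginary quadratic. Take for $\sigma$ a representation of $\mathrm U(1,1)$ whose parameter is attached to $A/E$, and take $\tau=1$. Then $G_k=\mathrm U(k+1,k+1)$, and $r$ is the analytic rank of $A$ over $E$. The conjecture of Birch and Swinnerton-Dyer thus predicts that the multiplicity in Corollary~\ref{cor:main} is the dimension of a spinor module for $A(E)\otimes\C$ with its height pairing. This is only an equality of numbers. We construct no action of the Mordell--Weil group, and we obtain no information about rational points.
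\end{rmk}

\subsection{Non-central zeros}

The same method applies to general linear groups, which are the unitary groups for $E=F\times F$. Here neither self-duality nor the endoscopic classification is needed.

\begin{thm}\label{thm:GL}
Let $\Pi$ and $\tau$ be unitary cuspidal representations of $\GL_m(\A)$ and $\GL_d(\A)$, with $\tau$ everywhere tempered. Let $z\in\C$. Assume either that $\Re z=\half$, or that $0<\Re z<1$ and $\Pi$ is everywhere tempered. Put $r=\ord_{s=z}L(s,\tau\times\Pi^\vee)$ and
\[
I=\Ind^{\GL_{m+2kd}(\A)}\Bigl((\tau|\cdot|^{z})^{\otimes k}\otimes\Pi\otimes(\tau|\cdot|^{z-1})^{\otimes k}\Bigr).
\]
Then
\[
\dim\Hom\bigl(I,\cA(\GL_{m+2kd})\bigr)=2^{\min(k,r)},
\]
and $I$ embeds in $\cA(\GL_{m+2kd})$ if and only if $r\ge k$.
\end{thm}

\begin{proof}
By \cite{JS} and multiplicity one for cusp forms, only the displayed cuspidal datum contributes. Twist $\Pi$ by $|\cdot|^{s_0}$, the first $k$ factors by $|\cdot|^{s_0+s_a}$, and the last $k$ factors by $|\cdot|^{s_0+t_b}$. Then $W_0=S_k\times S_k$. The exponents of $\Pi_v$ lie strictly between $\Re z-1$ and $\Re z$. So the proofs of (E1), (E3) and (E4) given for $\pi_k$ apply.

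The rank one operators between different blocks involve the numerators
\[
L^S(z+s_a,\tau\times\Pi^\vee),\quad L^S(1-z-t_b,\Pi\times\tau^\vee),\quad L^S(1+s_a-t_b,\tau\times\tau^\vee).
\]
Up to units these are $s_a^r$, $t_b^r$ and $(s_a-t_b)^{-1}$; for the second we use the functional equation. The denominators are units and the local operators converge. As in Lemma~\ref{lem:sigma}, (E2) holds with $c_w$ the product of these factors over the pairs of blocks that $w$ interchanges.

Let $T$ and $T'$ be the sets of factors, from the first and last groups respectively, that $w$ moves past $\Pi$. The factors $a$ and $b$ can be interchanged only if $a\in T$ or $b\in T'$. All such pairs are interchanged when the final order is $T'$, $T^c$, $\Pi$, $T'^c$, $T$. With $D=\prod_{a,b}(s_a-t_b)$ we obtain
\[
D\,\fC=\Delta^{-1}\sum_{T,T'}\Alt\Bigl(s_T^r\,t_{T'}^r\prod_{a\notin T,\ b\notin T'}(s_a-t_b)\cdot\cO\Bigr).
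\]

Let $R$ be the ring of pairs $(\xi,\xi')\in\C[x]\times\C[x]$ with $\xi\equiv\xi'\pmod{x^r}$. It is spanned by the pairs $(x^\alpha,x^\alpha)$ with $\alpha\ge0$ and the pairs $(x^\beta,0)$ and $(0,x^\beta)$ with $\beta\ge r$. To $2k$ elements of $R$ attach the determinant with rows
\[
\bigl(\xi(s_1),\dots,\xi(s_k),\xi'(t_1),\dots,\xi'(t_k)\bigr).
\]
These determinants, divided by $\Delta$, generate $D\fC$. The proof is that of \eqref{eq:alternants}, with the Vandermonde determinant of the squares replaced by that of the $s_a$ and $t_b$ together, for $a\notin T$ and $b\notin T'$.

Put $P=\prod_a(x-s_a)$ and $P'=\prod_b(x-t_b)$. It follows that $D\fC$ is the Fitting ideal of
\[
\bigl(\Lambda[x]/(P)\times\Lambda[x]/(P')\bigr)\big/\Lambda R\cong\Lambda[x]/(x^r,P,P').
\]
This is $\fF_r$ for $n=k$ and $(U,V)=(P,P'-P)$, and $D=\pm\Res(U,V)$. Propositions~\ref{prop:content} and~\ref{prop:fitt} give the dimension, and an embedding when $r\ge k$. When $r<k$ we have $1\in\fm\fC$. Then, as in the proof of Theorem~\ref{thm:main}, every $\Phi_\ell$ kills the vectors of Steinberg type at one unramified place.
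\end{proof}

\begin{cor}
Let $0<\Re z<1$ and $k\ge1$. Consider the automorphic forms on $\GL_{2k+1}(\Z)\backslash\GL_{2k+1}(\R)/\mathrm O(2k+1)$ that are eigenfunctions of the Hecke algebra at every prime $p$, with Satake eigenvalues $1$ (once), $p^{-z}$ ($k$ times) and $p^{1-z}$ ($k$ times). They form a space of dimension $2^{\min(k,r)}$, where $r$ is the order of vanishing of the Riemann zeta function at $z$.
\end{cor}

\begin{proof}
Take $F=\Q$ and $\Pi=\tau=1$ in Theorem~\ref{thm:GL}. The spherical vector generates $I$, so we may take for $h$ the projection onto the $K$-fixed vectors. The space in question is then $\cA(\pi)^h$, and Proposition~\ref{prop:content} applies.
\end{proof}

\end{document}
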